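# The kink diffusion law for the thermal sine-Gordon string via Dirichlet forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the linear mobility of the damped sine-Gordon equation with space-time white noise on a circle of length $L$, in the limit of small temperature $\varepsilon$. With $\rho:=4(\pi\varepsilon)^{-1/2}e^{-8/\varepsilon}$, the mobility is $(1+o(1))\,\pi^2\rho\,I_1(2\rho L)/I_0(2\rho L)$. The error is uniform over all lengths with $\rho L$ bounded from below, so the infinite volume limit may be taken first. It is also uniform over bounded masses, the overdamped equation included. This is the kink diffusion law of dislocation theory, with its prefactor and with the crossover of the activation energy from that of a kink pair to that of a single kink. We reduce the problem to a minimisation problem for the Dirichlet form of the Gibbs measure. The lower bound for the minimum comes from an exact identity, obtained by adding a kink to the Gibbs measure of winding number $-1$ and moving it along the circle. We need neither a comparison principle nor estimates on the rates at which kinks are created and annihilated.

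## 1 Introduction

A dislocation in a crystal, the phase along a Josephson transmission line and a chain of coupled pendula are all elastic strings in a periodic potential. At low temperature such a string rests in the valleys of the potential. It passes from one valley to the next in narrow layers, called *kinks* and *antikinks*. We ask how fast the string glides under a weak constant force. The standard model is
$$
M\,\partial_t^2u+\partial_tu=\partial_x^2u-\sin u+f+\sqrt{2\varepsilon}\,\xi,\qquad x\in\mathbb T:=\mathbb R/L\mathbb Z. \tag{1.1}
$$
Here $M\ge0$ is the mass density, $f$ the force, $\varepsilon$ the temperature and $\xi$ space-time white noise. The string starts in the thermal equilibrium belonging to $f=0$. Its *linear mobility* is the large time value of
$$
\kappa_M(t):=\frac1{Lt}\,\frac{\partial}{\partial f}\mathbf E^f[X_t]\Big|_{f=0},\qquad X_t:=\int_{\mathbb T}(u_t-u_0)\,dx. \tag{1.2}
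$$

The classical prediction treats the kinks as an ideal gas. A kink has energy $8$, moves with speed $2\pi f/8$ and shifts the string by $2\pi$ as it passes. Kinks and antikinks each have the density
$$
\rho:=\frac{4}{\sqrt{\pi\varepsilon}}\,e^{-8/\varepsilon},
$$
see [CKBT80]. The mobility of a long string should therefore be $\pi^2\rho$. This *kink diffusion law* goes back to J. Lothe and J. P. Hirth [LH59] and to A. Seeger and P. Schiller [SS66]. For the sine-Gordon string the soliton picture of the response was developed in [TMG78] and by M. Büttiker and R. Landauer [BL81]. The role of pair creation at weak driving was later debated in [BC95] and [HM96]. The law has the activation energy of one kink, although the string can only advance by creating pairs. For strings shorter than $1/\rho$ one expects the energy of a pair instead. This change of activation energy is used in the theory of plasticity of metals, see [SD18] and [BGD20].

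The rigorous results known to us concern other regimes. Brownian motion of a single kink was derived for the Allen–Cahn equation in [BDP95] and [Fu95]. Eyring–Kramers laws for parabolic equations on a fixed interval were proved in [BG13] and [Ba15]. P. Laarne [La25] obtained such a law for the Galerkin truncations of (1.1) with $M=f=0$ and fixed $L$. The static sine-Gordon measure with a prescribed number of kinks was analysed in [SSS25], on intervals shorter than $\varepsilon^{-1/2}$. T. D. Swinburne [Sw13] proved upper and lower bounds for the mobility of the overdamped discrete chain. His lower bound has an activation energy proportional to the length, and he leaves the effect of inertia for future work. We know of no derivation of the kink diffusion law from (1.1), even at the level of the exponential rate. The difficulty is that a long string contains arbitrarily many kinks, which keep being created and annihilated.

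We prove that for large $t$
$$
\kappa_M(t)=(1+o(1))\,\pi^2\rho\,\frac{I_1(2\rho L)}{I_0(2\rho L)}\qquad\text{as }\varepsilon\to0, \tag{1.3}
$$
uniformly in $L\ge\lambda_0/\rho$ and $0\le M\le M_0$, for any fixed $\lambda_0,M_0>0$. Here $I_k$ denotes the modified Bessel function.

Several of our tools are classical. The variational description of diffusion constants of reversible processes goes back to [KV86], and forward and backward martingales to [LZ88]. Inertial and overdamped diffusion constants of one particle are compared in [HP08]. The lower bound is an instance of Thomson's principle, which asks for a stationary flow of small energy. In [Sw13] the flow displaces the whole chain rigidly. Our flow carries one additional kink through an independent equilibrium string. It is exactly stationary, and it passes through all annihilations and creations of kinks automatically.

Section 2 introduces the Gibbs measures and the Dirichlet form, and proves static estimates that are uniform in $L$. Section 3 relates $\kappa_M(t)$ to the minimum $\kappa$ of a variational problem for this form. Section 4 determines the asymptotics of $\kappa$. Section 5 combines the two and yields (1.3).

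In summary, the contributions are these.

(i) We bound the difference between the mobility at mass $M$ and the variational constant $\kappa$ by static quantities, see Theorem 3.3.

(ii) We find the sharp low temperature asymptotics of $\kappa$, uniformly in the length, see Theorem 4.9.

(iii) We prove the kink diffusion law and its finite size crossover, with and without inertia, see Theorem 5.1 and Corollary 5.2.

## 2 The functional analytic setting

Let $V(a):=1-\cos a$. For an interval $J$, or for $J=\mathbb T$, put
$$
S_J(v):=\int_J\big(\tfrac12v'^2+V(v)\big)\,dx,\qquad S:=S_{\mathbb R},
$$
with value $\infty$ if $v$ is not locally absolutely continuous. The kink $m(x):=4\arctan e^x$ satisfies
$$
m'=2\operatorname{sech},\quad m''=\sin m,\quad V(m)=\tfrac12m'^2,\quad \int m'=2\pi,\quad S(m)=\int m'^2=8,
$$
and $m-\pi$ is odd.

Functions on $\mathbb T$ are viewed as $L$-periodic functions on $\mathbb R$. We write $(\cdot,\cdot)_{\mathbb T}$ and $|\cdot|_{\mathbb T}$ for the scalar product and norm of $L^2(\mathbb T)$. Further, $\langle g,h\rangle:=\int_{\mathbb R}gh\,dx$ and $\tau_xv:=v(\cdot+x)$. A functional is *$2\pi$-invariant* if it does not change under $v\mapsto v+2\pi$.

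**Condition 2.1.** A number $\lambda_0>0$ is fixed, and $L=L(\varepsilon)$ satisfies $\rho L\ge\lambda_0$.

*Remark 2.2.* Condition 2.1 is assumed in Sections 2 and 4. There all limits refer to $\varepsilon\to0$, and $\varepsilon$ is small. The constants $c,C>0$ depend neither on $\varepsilon$ nor on $L$. We write $O(\varepsilon^\infty)$ for a quantity that is $O(\varepsilon^N)$ for every $N$. Since the function $L(\varepsilon)$ is arbitrary, all limits are uniform in $L\ge\lambda_0/\rho$.

### 2.1 Gibbs measures and Dirichlet form

Let $p_s(a,b)$ be the kernel of $e^{-s\mathcal A}$, where $\mathcal A:=-\frac\varepsilon2\partial_a^2+V/\varepsilon$ on $L^2(\mathbb R)$. For $k\in\mathbb Z$ set
$$
Z_k(s):=\int_{-\pi}^{\pi}p_s(a,a+2\pi k)\,da,\qquad Z_k:=Z_k(L)=Z_{-k}.
$$
Let $\mathcal W^a$ be Wiener measure with variance $\varepsilon$ per unit length, started at $a$. Let $\mathcal W^{a,b}$ be the corresponding bridge measure on $[0,L]$, with the heat kernel as total mass. The Gibbs measure of winding number $k$ is
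$$
\mu_k(dv):=\frac1{Z_k}\int_{-\pi}^{\pi}\exp\Big(-\frac1\varepsilon\int_0^LV(v)\,dx\Big)\,\mathcal W^{a,a+2\pi k}(dv)\,da .
$$
Its expectation is denoted by $\mathbb E_k$. Paths are extended to $\mathbb R$ by $v(x+L)=v(x)+2\pi k$. Note that $|v(0)|\le\pi$. On $2\pi$-invariant functionals every $\mu_k$ is translation invariant, and $\mu_0$ is invariant under $v\mapsto-v$.

Let $q\in H^2_{\rm loc}(\mathbb R)$ with $q(x+L)=q(x)+2\pi j$, and let $\Psi$ be $2\pi$-invariant and bounded or non-negative. The Cameron–Martin formula gives
$$
Z_{k+j}\,\mathbb E_{k+j}[\Psi]=Z_k\,\mathbb E_k\big[\Psi(v+q)\,e^{-\delta_qS(v)/\varepsilon}\big], \tag{2.1}
$$
$$
\delta_qS(v):=\int_{\mathbb T}q'\,dv+\int_{\mathbb T}\big(\tfrac12q'^2+V(v+q)-V(v)\big)\,dx .
$$
The first integral is defined by partial integration.

Let $\mathcal D$ be the space of $2\pi$-invariant $C^1$-functions $F$ on $L^2(\mathbb T)$ that are bounded together with their gradient $DF$. Put $\mathsf a(u):=\int_{\mathbb T}u\,dx$ and
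$$
\mathcal E(H):=\frac1L\,\mathbb E_0|DH|_{\mathbb T}^2,\qquad \kappa:=\inf_{F\in\mathcal D}\mathcal E(\mathsf a+F). \tag{2.2}
$$
Up to the factor $\varepsilon L$, $\mathcal E$ is the Dirichlet form of (1.1) with $M=f=0$.

### 2.2 The transfer operator

Let $\bar p_s(a,b):=\sum_jp_s(a,b+2\pi j)$. Then
$$
\bar p_2(a,a)\le C\varepsilon^{-1/2}e^{-ca^2/\varepsilon},\qquad |a|\le\pi. \tag{2.3}
$$
Indeed, the terms with $j\ne0$ are bounded by the free heat kernel. For $j=0$ use the Feynman–Kac formula. The bridge deviates from $a$ by $|a|/2$ with probability at most $2e^{-ca^2/\varepsilon}$, and otherwise $V\ge ca^2$ along it.

**Proposition 2.3.** *Let $E_*$ be the bottom of the spectrum of $\mathcal A$. Then $E_*\to\frac12$, and for $k\in\{0,1\}$ and fixed $r\ge0$*
$$
Z_k(L-r)=(1+o(1))\,e^{-(L-r)E_*}e^{-2\rho L}I_k(2\rho L).
$$
*In particular,*
$$
\nu:=\rho\,\frac{Z_1}{Z_0}=(1+o(1))\,\rho\,\frac{I_1(2\rho L)}{I_0(2\rho L)}\ge c\rho. \tag{2.4}
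$$

*Proof.* Let $E_j(\theta)$, $j\ge0$, be the band functions of $\mathcal A$. Floquet theory [RS78, Sect. XIII.16] gives
$$
Z_k(s)=\frac1{2\pi}\int_{-\pi}^\pi\cos(k\theta)\sum_{j\ge0}e^{-sE_j(\theta)}\,d\theta .
$$
The substitution $a=2z+\pi$ turns $\mathcal Ay=Ey$ into Mathieu's equation
$$
y''+(8E/\varepsilon-2h^2-2h^2\cos2z)\,y=0,\qquad h=2/\varepsilon .
$$
Its first two stability intervals are $[a_0,b_1]$ and $[a_1,b_2]$. By [DLMF, 28.8.1, 28.8.2],
$$
a_j=-2h^2+2(2j+1)h+O(1),\qquad b_1-a_0=32\sqrt{2/\pi}\,h^{3/2}e^{-4h}\big(1+O(1/h)\big).
$$
Hence $E_*=E_0(0)\to\frac12$, $\min E_1\to\frac32$ and $E_0(\pi)-E_*=(4+o(1))\rho$.

The Hill discriminant $\mathsf D$ satisfies $\mathsf D(E_0(\theta))=2\cos\theta$. It is entire of order $\frac12$, so $\mathsf D(E)-2$ is a constant multiple of $\prod_{j\ge0}(1-E/E_j(0))$, see [MW66]. For $j\ge1$ we have $E_j(0)\ge\max(E_*+\frac12,\varepsilon j^2/8)$. On the lowest band the logarithmic derivative of $(\mathsf D(E)-2)/(E-E_*)$ is therefore $O(1/\varepsilon)$. The band has width $O(\rho)$, so this quotient is constant on it up to a factor $1+o(1)$. Consequently, uniformly in $\theta$,
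$$
E_0(\theta)-E_*=(2+o(1))\,\rho\,(1-\cos\theta).
$$

We may assume that $\rho L$ converges in $[\lambda_0,\infty]$. The term $j=0$ then has the asserted asymptotics, by dominated convergence if the limit is finite and by Laplace's method otherwise. For $s=L-r$ the other terms sum to at most $e^{-(s-2)(E_*+1/2)}Z_0(2)$. This is negligible by (2.3). ∎

**Lemma 2.4.** *Let $k\in\{0,-1\}$ and let $J$ be a fixed compact interval. Shift $v|_J$ by a multiple of $2\pi$ so that its initial value $a$ lies in $[-\pi,\pi)$. Under $\mu_k$ the law of this path is bounded above by the measure*
$$
C_J\,\varepsilon^{-1/2}\exp\Big(-\frac{ca^2}\varepsilon-\frac1\varepsilon\int_JV(v)\,dx\Big)\,\mathcal W^a(dv)\,da .
$$

*Proof.* Let $s:=L-|J|$ and let $b$ be the final value of the path. The law has the density $Z_k^{-1}e^{-\int_JV/\varepsilon}\,p_s(b,a+2\pi k)$ with respect to $\mathcal W^a(dv)\,da$.

The kernels $p_s$ are positive semidefinite, so $p_s(y,z)^2\le p_s(y,y)\,p_s(z,z)$. Their diagonals are $2\pi$-periodic. With the semigroup property and the Cauchy–Schwarz inequality we get
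$$
p_s(y,y)\le\Big(\int_{-\pi}^\pi\bar p_1(y,z)\,p_{s-2}(z,z)^{1/2}dz\Big)^2\le\bar p_2(y,y)\,Z_0(s-2).
$$
Now use (2.3), and $Z_0(s-2)\le C_JZ_k$ from Proposition 2.3. ∎

### 2.3 Local estimates

Put
$$
\|v\|:=\sup_x\frac{|v(x)|}{(1+|x|)^3},\qquad [v]:=\sup_x\frac{|v(x)|}{(1+|x|)^2}.
$$
Let $\mathcal X$ be the separable Banach space of continuous $v$ with $v(x)=o(|x|^3)$, normed by $\|\cdot\|$. Let $G(x):=\frac12e^{-|x|}$ and $G_L:=\sum_j\tau_{jL}G$. Let $\zeta$ be the centred Gaussian process with covariance $G(x-y)$, whose Cameron–Martin space is $H^1(\mathbb R)$. We define
$$
\zeta_\varepsilon:=\varepsilon^{-1/2}v,\qquad \eta_\varepsilon:=\varepsilon^{-1/2}\big(v-G*(v-\sin v)\big).
$$
For $h\in H^2(\mathbb T)$ let $e_h:=\exp(-\delta_{-\sqrt\varepsilon h}S/\varepsilon)$. By (2.1),
$$
\mathbb E_k[\Psi(v+\sqrt\varepsilon h)]=\mathbb E_k[\Psi\,e_h]. \tag{2.5}
$$
For $h\in C_c^\infty(\mathbb R)$ we define $e_h$ through the periodisation of $h$, and we put
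$$
e^0_h(\zeta):=\exp\big(\langle\zeta,h-h''\rangle-\tfrac12\|h\|_{H^1}^2\big).
$$
The functionals $\langle\cdot,h-h''\rangle$ separate the points of $\mathcal X$, since no non-zero solution of $v''=v$ lies in $\mathcal X$. They therefore generate the Borel $\sigma$-algebra.

**Proposition 2.5.** *Let $k\in\{0,-1\}$.*

(i) *$\mathbb E_k\exp(c[v]^2/\varepsilon)\le C$.*

(ii) *The sets $\{S\le s,\ |v(0)|\le\pi\}$ are compact in $\mathcal X$. If $\mathcal C\subset\{|v(0)|\le\pi\}$ is closed in $\mathcal X$ and $\Psi$ is continuous with $|\Psi(v)|\le C\|v\|$, then*
$$
\limsup\varepsilon\log\mathbb E_k[e^{\Psi/\varepsilon};\mathcal C]\le\sup_{\mathcal C}(\Psi-S).
$$

(iii) *If $e^{|x|/2}\phi\in L^2(\mathbb R)$, then $\mathbb E_k\exp\langle\eta_\varepsilon,\phi\rangle\le\exp\big(\frac12\langle\phi,G_L*\phi\rangle\big)$.*

(iv) *$\zeta_\varepsilon\to\zeta$ in law on $\mathcal X$. For $h\in C_c^\infty(\mathbb R)$ all moments of $e_h$ are bounded, and $e_h-e_h^0(\zeta_\varepsilon)\to0$ in probability.*

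*Proof.* (i) Let $o_j$ be the oscillation of $v$ on $[j,j+1]$. By Lemma 2.4 and translation invariance, $|v(0)|$ and every $o_j$ satisfy the asserted bound, with the same constants. Since
$$
[v]\le|v(0)|+C\sum_j(1+|j|)^{-2}o_j,
$$
the claim follows from Jensen's inequality.

(ii) On $\{[v]\le R\}$ locally uniform convergence implies convergence in $\mathcal X$. Compactness thus follows from the Arzelà–Ascoli theorem and the lower semicontinuity of $S$.

Let $s<\inf_{\mathcal C}S$. By (i) there is $R$ with $\mu_k([v]>R)\le Ce^{-s/\varepsilon}$. Let $\mathcal C_r$ be the uniform closure of the set of restrictions to $[-r,r]$ of functions in $\mathcal C\cap\{[v]\le R\}$. For some $r$ we have $S_{[-r,r]}>s$ on $\mathcal C_r$. Otherwise a diagonal subsequence would produce $v\in\mathcal C$ with $S(v)\le s$.

The set $\mathcal C_r+2\pi\mathbb Z$ is closed, and $\int_{-r}^rV(v)\,dx$ is bounded and continuous in $v$. Lemma 2.4, Schilder's theorem and Varadhan's lemma therefore give $\limsup\varepsilon\log\mu_k(\mathcal C)\le-s$. This is the claim for $\Psi=0$. The general case follows from the upper bound in Varadhan's lemma [DZ98, Sect. 4.3], whose moment condition holds by (i).

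(iii) For $h\in H^2(\mathbb T)$ Taylor's formula gives
$$
\log e_h=N(h)-\frac12\int_{\mathbb T}h'^2dx-\int_{\mathbb T}h^2\int_0^1(1-t)\cos(v-t\sqrt\varepsilon h)\,dt\,dx, \tag{2.6}
$$
where $N(h):=\varepsilon^{-1/2}\int_{\mathbb T}(h'\,dv+h\sin v\,dx)$. Since $\mathbb E_ke_h=1$,
$$
\mathbb E_ke^{N(h)}\le\exp\big(\tfrac12\|h\|^2_{H^1(\mathbb T)}\big). \tag{2.7}
$$
Take $h=G_L*\phi$, the periodisation of $G*\phi$. Then $N(h)=\langle\eta_\varepsilon,\phi\rangle$ and $\|h\|^2_{H^1(\mathbb T)}=\langle\phi,G_L*\phi\rangle$.

(iv) The moments are bounded by (2.6) and by (2.7) applied to multiples of $h$. The convergence in probability follows from (2.6) and (i). By (i) and Lemma 2.4 the family $\zeta_\varepsilon$ is tight in $\mathcal X$. Under any limit law every $e_h^0$ has mean one. This identifies the limit as the law of $\zeta$. ∎

## 3 The associated Markov processes

In this section $\varepsilon$, $L$ and $M$ are fixed, and constants may depend on them. The nonlinearity in (1.1) is bounded and globally Lipschitz. Hence (1.1) has a unique mild solution, with $u\in L^2(\mathbb T)$ if $M=0$ and with $(u,\partial_tu)\in L^2\times H^{-1}$ if $M>0$, see [DPZ14, Chap. 7]. We take $u_0$ with law $\mu_0$. For $M>0$ the initial velocity is an independent white noise of intensity $\varepsilon/M$. We write $\mathbf E$ for $\mathbf E^0$.

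Let $P_n$ be the projection onto the space $T_n$ of trigonometric polynomials of degree at most $n$. Let $\mu^n$ be the probability measure proportional to $e^{-S_{\mathbb T}/\varepsilon}$ on the cylinder $T_n/2\pi\mathbb Z$, with expectation $\mathbb E^n$. Let $\kappa^n$ be the analogue of $\kappa$ for $\mu^n$. The Galerkin equation for $f=0$ is
$$
M\ddot u+\dot u=-\nabla S_{\mathbb T}(u)+\sqrt{2\varepsilon}\,\dot\beta,\qquad u\in T_n, \tag{3.1}
$$
with a Brownian motion $\beta$ in $T_n$. Start it from $\mu^n$ and, if $M>0$, an independent centred Gaussian velocity of covariance $\varepsilon/M$. Modulo $2\pi$ the solution is then stationary and invariant in law under the time reversal $(u_s,\dot u_s)\mapsto(u_{t-s},-\dot u_{t-s})$. Let $X_t^n$ be the increment of $\mathsf a$ along it.

**Lemma 3.1.** *We have $\kappa^n\to\kappa$ and $\mathbf E(X^n_t)^2\to\mathbf EX_t^2$. The measures $\mu^n$ satisfy a Poincaré inequality uniformly in $n$. For $f=0$ the solution of (1.1), taken modulo $2\pi$, is invariant under time reversal.*

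*Proof.* Consider the analogue of $\mu_0$ with $V=0$. Under it the mean of $u$ is uniform modulo $2\pi$, and the other Fourier coefficients are independent Gaussian variables. The measures $\mu^n$ are uniformly bounded perturbations of its marginals. This gives the Poincaré inequality. Moreover,
$$
\Big|\int_{\mathbb T}\big(V(u)-V(P_nu)\big)dx\Big|\le\min\big(2L,\sqrt L\,|u-P_nu|_{\mathbb T}\big).
$$
Under the product measure the right side is independent of $P_nu$ and tends to zero. So the density of $\mu_0\circ P_n^{-1}$ with respect to $\mu^n$ tends to $1$ uniformly.

Composing test functions with $P_n$ now gives $\kappa\le\liminf\kappa^n$. Restricting $F\in\mathcal D$ to $T_n$ gives $\limsup\kappa^n\le\kappa$.

By Gronwall's lemma, the solutions of (3.1) with projected data and noise converge in mean square to the solution of (1.1). Their laws have densities tending uniformly to $1$ with respect to the stationary laws. The remaining claims follow. ∎

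The next statement is the usual fluctuation-dissipation relation.

**Proposition 3.2.** *$\kappa_M(t)=\mathbf E[X_t^2]/(2\varepsilon Lt)$.*

*Proof.* Let $Y_t:=\sqrt{2\varepsilon}\,\xi([0,t]\times\mathbb T)$. By Girsanov's theorem the derivative in (1.2) equals $\mathbf E[X_tY_t]/(2\varepsilon)$. Integration of (1.1) with $f=0$ gives
$$
Y_t-X_t=M\big[\mathsf a(\partial_su_s)\big]_0^t+\int_0^t\!\!\int_{\mathbb T}\sin u_s\,dx\,ds .
$$
The right side is even under time reversal, while $X_t$ is odd. Hence $\mathbf E[X_tY_t]=\mathbf EX_t^2$. ∎

**Theorem 3.3.** *Let $H\in\mathsf a+\mathcal D$, and suppose that $\omega:=DH$ is a bounded continuous map from $L^2(\mathbb T)$ to $H^2(\mathbb T)$. Put*
$$
\mathcal R(H):=\frac1L\,\mathbb E_0\big|(-\partial_x^2+\cos u)\,\omega(u)\big|_{\mathbb T}^2 .
$$
*Then*
$$
\limsup_{t\to\infty}\big(\sqrt{\kappa_M(t)}-\sqrt\kappa\big)^2\le M\,b(H),\qquad b(H):=\mathcal E(H)-\kappa+\sqrt{\mathcal E(H)\mathcal R(H)} .
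$$
*In particular, $\kappa_0(t)\to\kappa$.*

*Proof.* *Step 1: the minimiser.* By the Poincaré inequality, $\kappa^n$ is attained at some $H_n=\mathsf a+F_n$, with $F_n$ in the Sobolev space of $\mu^n$ and $\mathbb E^nF_n^2\le C$. By elliptic regularity $H_n$ is smooth and
$$
\varepsilon\Delta H_n=(\nabla S_{\mathbb T},\omega_n)_{\mathbb T},\qquad\omega_n:=\nabla H_n. \tag{3.2}
$$
The Hessian $B:=P_n(-\partial_x^2+\cos u)P_n$ of $S_{\mathbb T}$ is bounded for fixed $n$, and $B\ge-1$. Differentiate (3.2) and test with $\omega_n$ times the square of a cutoff function. Removing the cutoff gives Bochner's identity
$$
\varepsilon\,\mathbb E^n|\nabla^2H_n|_{\rm HS}^2=-\mathbb E^n(\omega_n,B\omega_n)_{\mathbb T}.
$$

On $T_n$ let $\tilde\omega:=P_n\omega$ and $d:=\tilde\omega-\omega_n$. By minimality, $d$ is orthogonal to $\omega_n$ in $L^2(\mu^n)$. Hence
$$
\mathbb E^n|d|^2_{\mathbb T}=\mathbb E^n|\tilde\omega|_{\mathbb T}^2-L\kappa^n,\qquad \mathbb E^n|d-\omega_n|_{\mathbb T}^2=\mathbb E^n|\tilde\omega|_{\mathbb T}^2 .
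$$
Furthermore,
$$
-(\omega_n,B\omega_n)_{\mathbb T}=-(d,Bd)_{\mathbb T}+(d-\omega_n,B\tilde\omega)_{\mathbb T}\le|d|_{\mathbb T}^2+|d-\omega_n|_{\mathbb T}\,|B\tilde\omega|_{\mathbb T}.
$$
Lemma 3.1, its proof and dominated convergence now yield
$$
\limsup_n\ \varepsilon\,\mathbb E^n|\nabla^2H_n|^2_{\rm HS}\le L\,b(H). \tag{3.3}
$$

*Step 2: decomposition of $H_n(u_t)$.* Let $M>0$ and $y:=\dot u$. Itô's formula for $M(\omega_n(u),y)_{\mathbb T}$, together with (3.2), gives
$$
H_n(u_t)-H_n(u_0)=\sqrt{2\varepsilon}\int_0^t(\omega_n,d\beta)_{\mathbb T}-M\big[(\omega_n,y)_{\mathbb T}\big]_0^t+\int_0^t\chi(u_s,y_s)\,ds, \tag{3.4}
$$
where $\chi:=M(\nabla^2H_n\,y,y)_{\mathbb T}-\varepsilon\operatorname{tr}\nabla^2H_n$. For $M=0$, (3.4) holds with the first term alone. The first term has variance $2\varepsilon Lt\kappa^n$. The second is bounded in $L^2$, uniformly in $n$ and $t$.

For the third term, note that $\mathbf E\chi^2=2\varepsilon^2\,\mathbb E^n|\nabla^2H_n|^2_{\rm HS}$. The symmetric part of the generator is $\mathcal S=\varepsilon M^{-2}\Delta_y-M^{-1}y\cdot\nabla_y$, and $\mathcal S\chi=-2\chi/M$. Add Dynkin's formulas for the process and for the process run backwards. This writes $\frac4M\int_0^t\chi\,ds$ as the sum of two martingale increments, each of variance $4t\,\mathbf E\chi^2/M$. Hence
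$$
\mathbf E\Big(\int_0^t\chi\,ds\Big)^2\le Mt\,\mathbf E\chi^2 .
$$
This argument applies directly if $\nabla^2H_n$ is replaced by a smooth symmetric matrix field of compact support. The bound extends to $\nabla^2H_n$ by approximation in $L^2(\mu^n)$.

*Step 3: conclusion.* The left side of (3.4) differs from $X_t^n$ by a term bounded in $L^2$. Divide by $\sqrt{2\varepsilon Lt}$ and let $n\to\infty$. By (3.3), Lemma 3.1 and Proposition 3.2,
$$
\big|\sqrt{\kappa_M(t)}-\sqrt\kappa\big|\le\sqrt{M\,b(H)}+Ct^{-1/2}.\qquad∎
$$

## 4 Analysis of the Dirichlet form by insertion of a kink

### 4.1 The cost of inserting a kink

The periodised kink is
$$
m_L(x):=\pi+\int_0^x\sum_jm'(y+jL)\,dy .
$$
It has winding number $1$, the function $m_L-\pi$ is odd, and $\|m_L-m\|\le CL^{-3}$. On $[-L/2,L/2]$ the difference $m_L-m$ and its first two derivatives are $O(e^{-L/2})$. On $\mathcal X$ we define the continuous functionals
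$$
\ell(v):=\frac{\langle v,m'\rangle}{2\pi},\qquad Q(v):=\int v^2\operatorname{sech}^2x\,dx,
$$
$$
W(v):=-\int\Big(\tfrac12m'^2\,V(v)+m''\,(v-\sin v)\Big)dx .
$$
By Taylor's formula,
$$
|W(v)|\le C\|v\|,\qquad|W(v)+Q(v)|\le C\|v\|^3. \tag{4.1}
$$

**Lemma 4.1.** *Let $w:=\exp\big((8-\delta_{m_L}S(v))/\varepsilon\big)$. For $2\pi$-invariant $\Psi\ge0$,*
$$
\mathbb E_0[\Psi]=\frac{\sqrt{\pi\varepsilon}}4\,\nu\;\mathbb E_{-1}\big[w\,\Psi(v+m_L)\big]. \tag{4.2}
$$
*Moreover,*
$$
|\varepsilon\log w+W(v)|\le Ce^{-L/4}(1+\|v\|). \tag{4.3}
$$

*Proof.* Formula (4.2) is (2.1) combined with the definitions of $\rho$ and $\nu$. For (4.3), write $\delta_{m_L}S$ as an integral over $[-L/2,L/2]$ and integrate $m_L'\,dv$ by parts. Then replace $m_L$ by $m$ and the interval by $\mathbb R$. Up to the stated error this gives
$$
\int\big(\tfrac12m'^2-m''v+V(v+m)-V(v)\big)dx .
$$
The integral equals $8+W(v)$, because $V(v+m)-V(v)=V(m)-V(m)V(v)+\sin m\sin v$. ∎

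For $S(v)<\infty$ we have $W(v)=S(v+m)-S(v)-S(m)$. The next inequality controls the passage of the inserted kink through an arbitrary configuration.

**Lemma 4.2.** *If $S(v)<\infty$, then $W(v)\le0.96\,S(v)$.*

*Proof.* The limits $v(\pm\infty)$ exist and lie in $2\pi\mathbb Z$. Let $s(a):=|\sin(a/2)|$, let $\Phi$ be a primitive of $2s=\sqrt{2V}$, and let $\Lambda(a):=a-\sin a$. Then $\Lambda'=s\,\Phi'$. Put $T(J):=\int_J|(\Phi\circ v)'|\,dx$ and $\alpha:=0.55$. We claim that for each cell $D=(2\pi j,2\pi j+2\pi)$
$$
\int_{v(\mathbb R)\cap D}(s-\alpha)_+\,d\Phi\le\frac\alpha2\,T\big(v^{-1}(D)\big). \tag{4.4}
$$

If $D\subset v(\mathbb R)$, then $T(v^{-1}(D))\ge8$. The substitution $y=\cos(a/2)$ shows that the left side equals
$$
4\big(\arccos\alpha-\alpha\sqrt{1-\alpha^2}\big)<4\cdot0.53<4\alpha .
$$
Otherwise both limits of $v$ lie on the same side of $D$. Then almost every value in $v(\mathbb R)\cap D$ is taken at least twice, and (4.4) follows from $(s-\alpha)_+\le\alpha$.

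Sum (4.4) over the cells and use $s\le\alpha+(s-\alpha)_+$. For every bounded interval $J$ we get
$$
\int_J(\Lambda\circ v)'\,dx\le\alpha\big(T(J)+\tfrac12T(\mathbb R)\big).
$$
Take $J=\{m'>r\}$ and integrate over $r\in(0,2)$. Since $(1+m')^2\le3(1+\frac12m'^2)$, we obtain
$$
\int m'(\Lambda\circ v)'\le\alpha\int(1+m')\sqrt{2V(v)}\,|v'|\le\alpha\sqrt3\int\Big(\tfrac12v'^2+\big(1+\tfrac12m'^2\big)V(v)\Big).
$$
Finally, $W(v)=\int m'(\Lambda\circ v)'-\frac12\int m'^2V(v)$ and $\alpha\sqrt3<0.96$. ∎

**Proposition 4.3.** *$\mathbb E_{-1}[w^{-1.02}]\le C$, and $\log w-Q(\zeta_\varepsilon)\to0$ in $\mu_{-1}$-probability.*

*Proof.* The convergence follows from (4.1), (4.3) and Proposition 2.5(i). By (4.3), Proposition 2.5(i) and Hölder's inequality, it remains to bound $\mathbb E_{-1}e^{1.04W/\varepsilon}$.

On $\{\|v\|\le\delta\}$ we have $W\le C\delta\|v\|^2$, by (4.1) and $Q\ge0$. For small $\delta$ this part is bounded by Proposition 2.5(i). On the closed set $\{\|v\|\ge\delta,\ |v(0)|\le\pi\}$ we have $\inf S>0$, by compactness of the level sets. Lemma 4.2 gives $1.04\,W-S\le-0.0016\,S$. So this part is exponentially small by Proposition 2.5(ii). ∎

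### 4.2 Locating the kinks

We locate the kinks of a configuration $u$ by its local average
$$
U(x):=\ell(\tau_xu)=\frac1{2\pi}(m'*u)(x).
$$
Let $\vartheta$ be a fixed smooth even probability density with $\vartheta(a)\le Ce^{-|a|}$, and put
$$
\vartheta_\varepsilon(a):=\varepsilon^{-1/2}\sum_j\vartheta\Big(\frac{a-\pi-2\pi j}{\sqrt\varepsilon}\Big),\qquad\Gamma:=m'*m'.
$$
The function $\vartheta_\varepsilon$ is even, $2\pi$-periodic and bounded by $C\varepsilon^{-1/2}$, and it has integral $1$ over a period. Also $0<\Gamma(x)\le Ce^{-|x|/2}$. The events that a kink or an antikink sits at the origin are
$$
K_+:=\big\{u:\ \|u-m_L-2\pi j\|\le\varepsilon^{1/3}\text{ for some }j\in\mathbb Z\big\},\qquad K_-:=-K_+ .
$$
They are disjoint, and we write $K:=K_+\cup K_-$. For $u=v+m_L$ with $|v(0)|\le\pi$ we have $U(0)=\pi+\ell(v)$. Moreover, $u\in K_+$ holds exactly if $\|v\|\le\varepsilon^{1/3}$.

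**Lemma 4.4.** *Uniformly in $u\in K$,*
$$
\int\Gamma\,\vartheta_\varepsilon(U)\,dx\le2\pi+o(1),\qquad\int e^{-|x|/2}\,\vartheta_\varepsilon(U)\,dx\le C.
$$

*Proof.* By symmetry let $u\in K_+$ with $j=0$. The function $U_m:=m'*m/2\pi$ increases from $0$ to $2\pi$, with $U_m(0)=\pi$ and $U_m'=\Gamma/2\pi$. Moreover,
$$
|U-U_m|+|U'-U_m'|\le C\varepsilon^{1/3}(1+|x|)^3 .
$$
On $[-1,1]$ we thus have $\Gamma=(2\pi+o(1))U'$, and $U$ takes values in $(0,2\pi)$. The substitution $a=U(x)$ gives both bounds for the integrals over $[-1,1]$.

For $1\le|x|\le\varepsilon^{-1/10}$ the distance of $U(x)$ from $\pi+2\pi\mathbb Z$ is at least $c$. There $\vartheta_\varepsilon(U)=O(\varepsilon^\infty)$. The remaining $x$ contribute $O(\varepsilon^\infty)$ by the decay of the weights. ∎

**Lemma 4.5.** *$\mathbf E\big[e^{Q(\zeta)}\vartheta(\ell(\zeta))\big]=\sqrt\pi$.*

*Proof.* The associated Legendre functions $P_n^1(\tanh x)$, $n\ge1$, solve
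$$
-h''+h=n(n+1)\operatorname{sech}^2x\;h
$$
and are complete in $L^2(\operatorname{sech}^2x\,dx)$. After normalisation they form an orthonormal basis $(h_n)$ of $H^1(\mathbb R)$ that diagonalises $Q$. Thus $\zeta=\sum\gamma_nh_n$ with independent standard normal $\gamma_n$, and
$$
Q(\zeta)=\sum_{n\ge1}\frac{\gamma_n^2}{n(n+1)} .
$$
We have $h_1=\sqrt{3/32}\,m'$ and $\ell(h_1)=\sqrt6/2\pi$. The term $n=1$ cancels the Gaussian weight of $\gamma_1$. Integrating over $\gamma_1$ first, we obtain
$$
\frac1{\sqrt{2\pi}}\cdot\frac{2\pi}{\sqrt6}\cdot\prod_{n\ge2}\Big(1-\frac2{n(n+1)}\Big)^{-1/2}=\sqrt{\frac\pi3}\cdot\sqrt3=\sqrt\pi.\qquad∎
$$

**Proposition 4.6.** *If $\vartheta$ is supported in $[-1,1]$, then*
$$
\mathbb E_0[\vartheta_\varepsilon(U(0));K]=\big(\tfrac\pi2+o(1)\big)\nu,\qquad\mathbb E_0[\vartheta_\varepsilon(U(0));K^c]=O(\varepsilon^\infty)\,\nu .
$$

*Proof.* *Step 1: fluctuations transversal to the kink.* Let $k_0:=G*m'/\ell(G*m')$ and $\Pi v:=v-\ell(v)k_0$. On $H^1(\mathbb R)$, $\Pi$ is the orthogonal projection onto $\{\ell=0\}$. The Pöschl–Teller operator $-\partial_x^2-2\operatorname{sech}^2x$ has exactly one negative eigenvalue, with eigenfunction $m'$. Hence $\ell(h)=0$ implies $\int h'^2\ge2Q(h)$. Since also $\int h^2\ge Q(h)$, we get
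$$
Q(\Pi h)\le\tfrac13\|h\|^2_{H^1}\qquad\text{for all }h\in H^1(\mathbb R).
$$
So the covariance operator $\Sigma$ of $\operatorname{sech}\cdot\,\Pi\zeta$ on $L^2(\mathbb R)$ has norm at most $\frac13$.

Let $\Sigma_L$ be the same operator with $G$ replaced by $G_L$. Its kernel is bounded by $C\operatorname{sech}x\operatorname{sech}y$ and converges pointwise. Thus $\Sigma_L\to\Sigma$ in operator norm, with bounded traces. For $Y:=\operatorname{sech}\cdot\,\Pi\eta_\varepsilon$ and $\phi\in L^2(\mathbb R)$, Proposition 2.5(iii) gives
$$
\mathbb E_{-1}e^{\langle Y,\phi\rangle}\le e^{\langle\phi,\Sigma_L\phi\rangle/2}.
$$
Average this over centred Gaussian $\phi$ of covariance $2.8$ times the identity, in increasing finite-dimensional subspaces. This yields
$$
\mathbb E_{-1}\exp\big(1.4\,Q(\Pi\eta_\varepsilon)\big)\le\det(1-2.8\,\Sigma_L)^{-1/2}\le C. \tag{4.5}
$$

*Step 2: configurations near a kink.* For small $\delta>0$ let
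$$
\Xi:=\mathbf 1_{\{\|v\|\le\delta\}}\,w\,\vartheta(\ell(\zeta_\varepsilon)).
$$
On $\{\Xi\ne0\}$ we have $|\ell(\zeta_\varepsilon)|\le1$ and $|\zeta_\varepsilon-\eta_\varepsilon|\le C\delta^2\|\zeta_\varepsilon\|(1+|x|)^9$. Write $\zeta_\varepsilon=\Pi\eta_\varepsilon+\Pi(\zeta_\varepsilon-\eta_\varepsilon)+\ell(\zeta_\varepsilon)k_0$. With (4.1) and (4.3) we get on this event
$$
\log w\le1.1\,Q(\Pi\eta_\varepsilon)+C\delta\|\zeta_\varepsilon\|^2+C .
$$
By (4.5), Proposition 2.5(i) and Hölder's inequality, we can fix $\delta$ so small that $\Xi$ is bounded in $L^{1.2}(\mu_{-1})$. Propositions 2.5(iv) and 4.3 and Lemma 4.5 then give $\mathbb E_{-1}\Xi\to\sqrt\pi$. By Proposition 2.5(i),
$$
\mu_{-1}(\|v\|>\varepsilon^{1/3})=O(\varepsilon^\infty), \tag{4.6}
$$
so $\mathbb E_{-1}[\Xi;\|v\|>\varepsilon^{1/3}]=O(\varepsilon^\infty)$.

For $u=v+m_L$ with $\|v\|\le\delta$ we have $\sqrt\varepsilon\,\vartheta_\varepsilon(U(0))=\vartheta(\ell(\zeta_\varepsilon))$. By (4.2), $K_+$ therefore contributes $(\frac\pi4+o(1))\nu$. The rest of the $\delta$-neighbourhood of $m_L+2\pi\mathbb Z$ contributes $O(\varepsilon^\infty)\nu$. By symmetry the same holds for $-m_L$.

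*Step 3: all other configurations.* Suppose that $S(u)\le8$ and $\ell(u)=\pi$. Then $u(z)=\pi$ for some $z$. On each of the two half-lines ending at $z$, Bogomol'nyi's bound $\frac12u'^2+V(u)\ge\sqrt{2V(u)}\,|u'|$ shows that the action is at least $4$. Equality forces $u=m(\pm(\cdot-z))$ on each half-line. If the two signs differed, $u-\pi$ would have one sign, contradicting $\ell(u)=\pi$. So they agree, and $\ell(u)=\pi$ gives $z=0$. Thus $u=m$ or $u=2\pi-m$.

For $\beta>0$ let $\mathcal C_\beta$ be the closed set of $u$ with
$$
|u(0)|\le\pi,\qquad\operatorname{dist}\big(\ell(u),\pi+2\pi\mathbb Z\big)\le\beta,\qquad\operatorname{dist}\big(u,\{\pm m\}+2\pi\mathbb Z\big)\ge\delta/2 .
$$
By the preceding paragraph and the compactness of level sets, $\inf_{\mathcal C_\beta}S>8$ for some $\beta$. Every configuration with $\vartheta_\varepsilon(U(0))\ne0$ that is not covered by Step 2 lies in $\mathcal C_\beta$. By Proposition 2.5(ii) these configurations contribute at most $e^{-(8+c)/\varepsilon}$. By (2.4) this is $O(\varepsilon^\infty)\nu$. ∎

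### 4.3 The upper bound

**Proposition 4.7.** *There is a function $H$ as in Theorem 3.3 with*
$$
\mathcal E(H)\le(\pi^2+o(1))\,\nu,\qquad\mathcal R(H)\le C\varepsilon^{1/3}\nu .
$$

*Proof.* Let $\vartheta$ be supported in $[-1,1]$, and put
$$
\Theta(a):=2\pi\int_0^a\vartheta_\varepsilon,\qquad H(u):=\int_{\mathbb T}\Theta(U)\,dx .
$$
Since $\Theta(a)-a$ is $2\pi$-periodic and $\mathsf a(U)=\mathsf a(u)$, we have $H\in\mathsf a+\mathcal D$. The gradient $\omega=m'*\vartheta_\varepsilon(U)$ has the required regularity. By translation invariance, Lemma 4.4 and Proposition 4.6,
$$
\mathcal E(H)=\mathbb E_0\Big[\vartheta_\varepsilon(U(0))\int\Gamma\,\vartheta_\varepsilon(U)\,dx\Big]\le(2\pi+o(1))\,\frac\pi2\,\nu+O(\varepsilon^\infty)\,\nu .
$$

Next, $m'''=m'\cos m$. Therefore
$$
(-\partial_y^2+\cos u)\,\omega(y)=\int r_x(y)\,\vartheta_\varepsilon(U(x))\,dx,\qquad r_x(y):=\big(\cos u(y)-\cos m(y-x)\big)\,m'(y-x).
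$$
Translation invariance gives
$$
\mathcal R(H)=\mathbb E_0\Big[\vartheta_\varepsilon(U(0))\int\langle r_0,r_x\rangle\,\vartheta_\varepsilon(U(x))\,dx\Big].
$$
We always have $|\langle r_0,r_x\rangle|\le4\Gamma(x)$. On $K$ we have $|r_0(y)|\le C\varepsilon^{1/3}(1+|y|)^3m'(y)$, and hence $|\langle r_0,r_x\rangle|\le C\varepsilon^{1/3}e^{-|x|/2}$. Lemma 4.4 and Proposition 4.6 give the second bound. ∎

### 4.4 The lower bound

**Proposition 4.8.** *$\kappa\ge(\pi^2-o(1))\,\nu$.*

*Proof.* Let $F\in\mathcal D$. Averaging $F$ over translations and passing to its odd part does not increase $\mathcal E(\mathsf a+F)$, by convexity. So we may assume that $F$ is translation invariant and odd. Then $\omega:=1+DF$ satisfies $\omega(\tau_xu)=\tau_x\omega(u)$ and $\omega(-u)=\omega(u)$. Put
$$
\mathsf e:=\mathcal E(\mathsf a+F)/\nu,\qquad\Omega(u):=\langle\omega(u),m'\rangle,\qquad\vartheta:=\pi^{-1}\operatorname{sech}.
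$$
All constants and error terms below are independent of $F$.

*Step 1: an exact identity.* Let $h\in C_c^\infty(\mathbb R)$, and let $q$ be the sum of $m_L$ and the periodisation of $\sqrt\varepsilon h$. By translation invariance of $F$ and of $\mu_{-1}$, the expectation
$$
\mathbb E_{-1}F(v+\tau_xq)=\mathbb E_{-1}F(\tau_{-x}v+q)
$$
does not depend on $x$. Differentiation at $x=0$ gives $\mathbb E_{-1}(DF(v+q),q')_{\mathbb T}=0$. Add $(1,q')_{\mathbb T}=2\pi$, unfold the integral to $\mathbb R$ and use (2.5). We obtain
$$
\mathbb E_{-1}\big[e_h\,\langle\omega(v+m_L),\,m'+\sqrt\varepsilon\,h'\rangle\big]=2\pi. \tag{4.7}
$$

*Step 2: two bounds by the energy.* For $\phi\in L^1(\mathbb R)$, translation invariance and Young's inequality give $\mathbb E_0\langle\omega,\phi\rangle^2\le\|\phi\|_{L^1}^2\,\mathsf e\,\nu$. By (4.2),
$$
\mathbb E_{-1}\big[w\,\langle\omega(v+m_L),\phi\rangle^2\big]\le C\|\phi\|_{L^1}^2\,\varepsilon^{-1/2}\,\mathsf e. \tag{4.8}
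$$

For the sharp bound, fix $u$ and put $\sigma(x):=\vartheta_\varepsilon(U(x))\mathbf 1_K(\tau_xu)$. Consider the operator $\mathcal T\phi:=\sqrt\sigma\,(m'*\phi)$ on $L^2(\mathbb T)$. Then $\mathcal T\mathcal T^*\phi=\sqrt\sigma\;\Gamma*(\sqrt\sigma\,\phi)$ has a non-negative symmetric kernel. Lemma 4.4 gives $\mathcal T\mathcal T^*\sqrt\sigma\le(2\pi+o(1))\sqrt\sigma$. By Schur's test,
$$
\int_{\mathbb T}\sigma(x)\,\Omega(\tau_xu)^2\,dx=|\mathcal T\omega(u)|^2_{\mathbb T}\le(2\pi+o(1))\,|\omega(u)|_{\mathbb T}^2 .
$$
Take expectations and divide by $L$. The events $K_+$ and $K_-$ contribute equally, so
$$
\mathbb E_0\big[\vartheta_\varepsilon(U(0))\,\Omega^2;K_+\big]\le(\pi+o(1))\,\mathsf e\,\nu .
$$
For $u=v+m_L$ we have $\vartheta(\ell(\zeta_\varepsilon))\le\sqrt\varepsilon\,\vartheta_\varepsilon(U(0))$. Hence (4.2) yields
$$
\mathbb E_{-1}\big[w\,\vartheta(\ell(\zeta_\varepsilon))\,\Omega(v+m_L)^2;\ \|v\|\le\varepsilon^{1/3}\big]\le(4\sqrt\pi+o(1))\,\mathsf e. \tag{4.9}
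$$

*Step 3: choice of the profiles.* The weight $\psi:=e^{-Q(\zeta)}/\vartheta(\ell(\zeta))$ has all moments, and $\mathbf E\psi^{-1}=\sqrt\pi$ by Lemma 4.5. Let $\mathbf P$ be the law of $\zeta$.

The span of the $e_h^0$, $h\in C_c^\infty(\mathbb R)$, is dense in $L^2(\psi\,\mathbf P)$. Indeed, let $\phi$ be orthogonal to it. The finite signed measure $\phi\psi\,\mathbf P$ then has vanishing Laplace transform on the linear space of functionals $\langle\cdot,h-h''\rangle$. These generate the $\sigma$-algebra, so $\phi=0$.

The function $g_*:=1/(\sqrt\pi\,\psi)$ satisfies $\mathbf Eg_*=1$ and $\mathbf E[g_*^2\psi]=1/\sqrt\pi$. The functional $g\mapsto\mathbf Eg$ is continuous on $L^2(\psi\,\mathbf P)$, and $\mathbf Ee_h^0=1$. Given $\delta>0$, there is therefore a finite sum $g=\sum_jc_je^0_{h_j}$ with real coefficients such that
$$
\sum_jc_j=1,\qquad\mathbf E[g^2\psi]\le\frac{1+\delta}{\sqrt\pi}.
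$$
Put $g_\varepsilon:=\sum_jc_je_{h_j}$. By Propositions 2.5 and 4.3, the variable $g_\varepsilon^2/(w\,\vartheta(\ell(\zeta_\varepsilon)))$ converges in law to $g^2\psi$ and is bounded in $L^{1.01}(\mu_{-1})$. Hence
$$
\mathbb E_{-1}\Big[\frac{g_\varepsilon^2}{w\,\vartheta(\ell(\zeta_\varepsilon))}\Big]\le\frac{1+\delta}{\sqrt\pi}+o(1). \tag{4.10}
$$

*Step 4: conclusion.* Sum (4.7) with the weights $c_j$:
$$
2\pi=\mathbb E_{-1}\big[g_\varepsilon\,\Omega(v+m_L)\big]+\sqrt\varepsilon\sum_jc_j\,\mathbb E_{-1}\big[e_{h_j}\langle\omega(v+m_L),h_j'\rangle\big].
$$
We estimate three parts by the Cauchy–Schwarz inequality.

- By (4.8) and $\mathbb E_{-1}[e_{h_j}^2/w]\le C$, the last term is $O(\varepsilon^{1/4})\sqrt{\mathsf e}$.
- By (4.6), Proposition 4.3 and Hölder's inequality, $\mathbb E_{-1}[g_\varepsilon^2/w;\|v\|>\varepsilon^{1/3}]=O(\varepsilon^\infty)$. With (4.8), the event $\{\|v\|>\varepsilon^{1/3}\}$ contributes $O(\varepsilon^\infty)\sqrt{\mathsf e}$ to the first term.
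- By (4.9) and (4.10), the complementary event contributes at most $(2\sqrt{1+\delta}+o(1))\sqrt{\mathsf e}$.

Thus $2\pi\le(2\sqrt{1+\delta}+o(1))\sqrt{\mathsf e}$. Take the infimum over $F$, let $\varepsilon\to0$, and then let $\delta\to0$. ∎

We collect the results of this section.

**Theorem 4.9.** *Under Condition 2.1,*
$$
\kappa=(1+o(1))\,\pi^2\rho\,\frac{I_1(2\rho L)}{I_0(2\rho L)} .
$$
*Moreover, the function $H$ of Proposition 4.7 satisfies $b(H)=o(\kappa)$.*

*Proof.* Combine (2.4) with Propositions 4.7 and 4.8. ∎

## 5 Application to the sine-Gordon string at low temperature

We return to equation (1.1) and its mobility (1.2). Put
$$
\kappa_{\rm kink}(\varepsilon,L):=\frac{4\pi^{3/2}}{\sqrt\varepsilon}\,e^{-8/\varepsilon}\;\frac{I_1(2\rho L)}{I_0(2\rho L)},\qquad\rho=\frac4{\sqrt{\pi\varepsilon}}\,e^{-8/\varepsilon}.
$$

**Theorem 5.1.** *For all $\lambda_0,M_0\in(0,\infty)$,*
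$$
\lim_{\varepsilon\to0}\ \sup_{L\ge\lambda_0/\rho}\ \sup_{0\le M\le M_0}\ \limsup_{t\to\infty}\ \Big|\frac{\kappa_M(t)}{\kappa_{\rm kink}(\varepsilon,L)}-1\Big|=0 .
$$
*For $M=0$ the limit of $\kappa_M(t)$ as $t\to\infty$ exists.*

*Proof.* Apply Theorem 3.3 to the function $H$ of Proposition 4.7, which does not depend on $M$. Then use Theorem 4.9 and Remark 2.2. ∎

By Proposition 3.2, the theorem also determines the diffusion constant of the centre of mass of the unforced string. It is asymptotic to $\varepsilon\,\kappa_{\rm kink}/L$.

**Corollary 5.2.** *Fix $M\ge0$, and let $\kappa_M$ denote any limit point of $\kappa_M(t)$ as $t\to\infty$.*

(i) *If $\varepsilon\to0$ and $\rho L\to\infty$, and in particular if $L\to\infty$ before $\varepsilon\to0$, then*
$$
\kappa_M=(1+o(1))\,4\pi^{3/2}\,\varepsilon^{-1/2}\,e^{-8/\varepsilon}.
$$

(ii) *If $L=\lambda/\rho$, with first $\varepsilon\to0$ and then $\lambda\to0$, then*
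$$
\kappa_M=(1+o(1))\,16\pi\,L\,\varepsilon^{-1}\,e^{-16/\varepsilon}.
$$

*Proof.* The quotient $I_1(2\lambda)/I_0(2\lambda)$ tends to $1$ as $\lambda\to\infty$ and is asymptotic to $\lambda$ as $\lambda\to0$. ∎

*Remark 5.3.* Part (i) is the kink diffusion law: the mobility does not depend on the length and has the activation energy of one kink. In part (ii) it is proportional to the length and has the activation energy of a pair. The results concern the linear response at $f=0$. They do not cover a fixed positive force, or lengths exponentially smaller than $1/\rho$. The cosine potential enters the explicit constants and, in an essential way, Lemma 4.2.
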